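# A character formula for the discrete series of affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ciubotaru and Opdam label the discrete series of a semisimple affine Hecke algebra with positive parameters by elliptic characters of the affine Weyl group. We give a closed formula for the whole character in terms of this label. It holds for every root datum, every positive parameter and every elliptic character. We also prove that on each parameter chamber the discrete series character is an integral Laurent polynomial, and we give a wall-crossing formula. This settles two questions of Ciubotaru and Opdam: limits of discrete series do not depend on the curve of approach, and the limits from opposite chambers differ by the determinant character of the analytic R-group.

## 1. Introduction

### Notation

Let $(X,R,Y,R^\vee,F)$ be a semisimple based root datum with Weyl group $W_0$. Give $E=X\otimes\mathbb R$ an invariant inner product, so that $\alpha^\vee=2\alpha/|\alpha|^2$. Write $\mathrm{pr}_L$ for the orthogonal projection onto a subspace $L$. Let $W=X\rtimes W_0$, with simple affine reflections $S$. An element $t_xu\in W$ is *elliptic* if the fixed space $E^u$ is zero.

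Let $\Lambda=\mathbb C[v^{\pm1}]$, with one variable $v_s$ for each conjugacy class of simple affine reflections. The generic Hecke algebra $\mathcal H_\Lambda$ has basis $N_w$, with $(N_s-v_s)(N_s+v_s^{-1})=0$, and Bernstein elements $\theta_x$. We write positive parameters as $v_s=e^{\kappa(s)}$, with $\kappa$ in a real vector space $\mathcal Q$, and denote the specialization by $\mathcal H_\kappa$. Modules are finite-dimensional. Virtual modules have complex coefficients and are identified with their characters.

A weight of the $\theta_x$ has the form $ze^\lambda$, with $z\in\mathbb T=\operatorname{Hom}(X,S^1)$ and *real part* $\lambda=\sum_{\alpha\in F}\lambda_\alpha\alpha^\vee\in E$. A module is *tempered* if all its weights have all $\lambda_\alpha\le0$. It is a *discrete series* if it is irreducible and these inequalities are strict.

For $P\subset F$, let $\mathcal H^P$ be the parabolic subalgebra, with induction $i_P$ and restriction $r_P$. Put $E^P=P^\perp$, and let $D_P$ be the dominant facet that is open in $E^P$. The *exponent* of an irreducible $\mathcal H^P$-module is the projection to $E^P$ of the real part of any of its weights. Let $r_P^0\pi$ be the summand of $r_P\pi$ of exponent $0$. A virtual module is *supertempered* if it is a combination of tempered modules and $r_P^0\pi=0$ for all $P\ne F$.

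Each module has a scaling limit, which is a representation of $W$ (see §2). The restriction of its character to the elliptic elements is the *elliptic class* of the module. This map kills the image of $i_P$ for $P\ne F$. It is an isometry from the Euler–Poincaré pairing $EP$ to the positive definite elliptic pairing of $W$ [OS09; CO, §§1–2].

### Previous results

Building on [OS10, COT], Ciubotaru and Opdam proved the following, together with a formula for formal degrees.

**Theorem CO** ([CO, Theorem 1.1]). *There is an orthonormal set $\mathcal B$ of elliptic virtual characters of $W$, and for each $b\in\mathcal B$ a complement $\mathcal Q_b\subset\mathcal Q$ of finitely many hyperplanes, with these properties.*

- *The discrete series $\pi_{b,\kappa}$ of $\mathcal H_\kappa$ are indexed by the $b$ with $\kappa\in\mathcal Q_b$.*
- *On each chamber $C$ of $\mathcal Q_b$, the character of $\pi_{b,\kappa}$ is continuous in $\kappa$, and its elliptic class is $\varepsilon_Cb$ with $\varepsilon_C=\pm1$.*
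- *Its central character is $W_0r_b(\kappa)$, where $r_b:X\to\Lambda^\times$ is a homomorphism whose values are roots of unity times monomials.*

They write $\mathrm{Ind}_D(b;\kappa)=\varepsilon_C\pi_{b,\kappa}$. The theorem says that $b$ determines the character, but does not say what the character is. To my knowledge, the best results on that question are the following.

- On elliptic classes there is a formula in terms of spin characters [CT, COT].
- For parameters of geometric origin there are algorithms: the Lusztig–Shoji algorithm for Weyl group characters, and the algorithm of [L95].
- For classical types, Ciubotaru, Kato and Kato [CKK] use exotic geometry to obtain an inductive algorithm, a wall-crossing identity and the irreducibility of limits.
- By [CO, §§3–4], the character is algebraic along curves in $\mathcal Q$. In the non-simply-laced types it is piecewise rational, by a case-by-case argument.

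The recent algorithm of Mackie [Ma] for composition factors takes the tempered modules as input.

In their introduction, Ciubotaru and Opdam state the expectation that the limit of $\pi_{b,\kappa}$ at a boundary point of $C$ is independent of the curve used to define it. They also ask how the limits from opposite chambers are related in terms of the analytic R-group.

### New results

In §2 we attach to every virtual module $\pi$ a class function on $W$ of the form
$$
\Theta_\pi(t_xu)=\sum_{z\in\mathbb T,\ uz=z}z(x)\,\Theta_z(u,\mathrm{pr}_{E^u}x),\tag{1}
$$
where each $\Theta_z(u,\cdot)$ is continuous on $E^u$. It has three properties.

- $\Theta_z(\cdot,0)$ is the character of the stabilizer $W_z\subset W_0$ on the $z$-eigenspace of the scaling limit.
- For dominant $x$, we have $\Theta_z(1,x)=\sum_\lambda\operatorname{mult}_\pi(ze^\lambda)\,e^{(\lambda,x)}$.
- $\Theta_\pi$ gives every trace $\operatorname{tr}\pi(N_w)$ explicitly, through character tables of finite Hecke algebras (Proposition 2).

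Fix $\kappa$ and $z$. Put $R_z=\{\alpha\in R:s_\alpha\in W_z\}$. For $\alpha\in R_z$ we have $z(\alpha)=\pm1$, and we put
$$k_\alpha=\kappa(s_\alpha)+z(\alpha)\kappa(t_\alpha s_\alpha).$$
For a subspace $L\subset E$, let $\mathcal F_L$ be the space of functions on $\{u\in W_z:E^u=L\}$. Define an operator $\Omega_L$ on $\mathcal F_L$, and for a hyperplane $H\subset L$ a map $J_{L,H}:\mathcal F_H\to\mathcal F_L$, by
$$
(\Omega_L\varphi)(u)=\frac12\sum_{\alpha,\beta\in R_z^+\cap L^\perp}k_\alpha k_\beta\,\big(\alpha^\vee,(1-u)^{-1}\beta^\vee\big)\,\varphi(us_\alpha s_\beta),
$$
$$
(J_{L,H}\varphi)(u)=\frac12\sum_{\alpha\in R_z^+,\ L\cap\alpha^\perp=H}k_\alpha\,|\mathrm{pr}_L\alpha^\vee|\,\varphi(us_\alpha).
$$
The inverse of $1-u$ is taken on $L^\perp$, and terms with coefficient zero are omitted. Lemma 3 shows that both maps are well defined. Let $\Pi_L^c$ be the projection onto the generalized $c$-eigenspace of $\Omega_L$.

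A class function $f$ on the elliptic elements of $W$ has a Fourier expansion $f(t_xu)=\sum_{uz=z}z(x)f_z(u)$ on each finite group $X/(1-u)X$. This defines $f_z\in\mathcal F_0$.

**Theorem A (character formula).** *For every $\kappa\in\mathcal Q$ and every elliptic class function $f$, there is a unique supertempered virtual module $I(f;\kappa)$ with elliptic class $f$. In particular, $I(b;\kappa)=\mathrm{Ind}_D(b;\kappa)$ whenever the latter is defined. For $u\in W_z$ with $d=\dim E^u$, and generic $x\in E^u$, its character is given by*
$$
\boxed{\ \Theta_z(u,x)=\sum_{L_\bullet,\,c_\bullet}\ \prod_{i=1}^d\frac{-e^{-n_ix_i}}{n_i}\ \Big(\Pi^{c_d}_{L_d}J_{L_d,L_{d-1}}\cdots\Pi^{c_1}_{L_1}J_{L_1,L_0}\Pi^{c_0}_{L_0}f_z\Big)(u).\ }\tag{2}
$$
*The sum is over complete flags $0=L_0\subset\dots\subset L_d=E^u$ and real numbers $c_0>\dots>c_d$ such that*
$$x_1/n_1>x_2/n_2>\dots>x_d/n_d.\tag{3}$$
*Here $n_i=\sqrt{c_{i-1}-c_i}$, and $x_i$ is the length of the component of $x$ in $L_i\cap L_{i-1}^\perp$. Only finitely many terms are nonzero. For non-generic $x$, formula (2) holds with (3) tested at any sufficiently close generic point.*

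Here "generic" means outside a finite union of hyperplanes. The right side of (2) involves only $f$, $\kappa$ and linear algebra on the Weyl group. The existence and uniqueness of $I(f;\kappa)$ is the Hecke algebra analogue of Herb's results [He]. The formula is the new part.

**Theorem B (polynomiality).** *Let $C$ be a chamber of $\mathcal Q_b$, and let $\mathcal O_b$ be the ring of integers of the number field generated by the values of $b$. There is a unique $\Lambda$-linear trace $\chi_C:\mathcal H_\Lambda\to\Lambda$ whose specialization $\chi_{C,\kappa}$ is $\pi_{b,\kappa}$ for all $\kappa\in C$. Moreover:*

1. *$\chi_C(N_w)\in\mathcal O_b[v^{\pm1}]$ for all $w\in W$.*
2. *Every specialization of $\chi_C$ at nonzero complex parameters is the character of a genuine module.*
3. *For all $\kappa\in\mathcal Q$, the elliptic class of $\chi_{C,\kappa}$ is $\varepsilon_Cb$. This module is a discrete series exactly when $\kappa\in C$, and is tempered exactly when $\kappa\in\overline C$.*
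4. *The limit of discrete series at $\kappa_0\in\partial C$ defined in [CO] is $\chi_{C,\kappa_0}$, for every choice of curve and model.*

For a module $\pi$, let $r_P^+\pi$ be the summand of $r_P\pi$ whose weights satisfy $\lambda_\alpha>0$ for all $\alpha\in F\setminus P$. This condition depends only on the exponent.

**Theorem C (wall-crossing).** *Let $C$ be a chamber of $\mathcal Q_b$.*

1. *For any chamber $C'$ of $\mathcal Q_b$ and generic $\kappa\in C'$,*
$$\pi_{b,\kappa}=\varepsilon_C\varepsilon_{C'}\sum_{P\subset F}(-1)^{|F\setminus P|}\,i_P\,r_P^+\chi_{C,\kappa}.$$
2. *Let $\kappa_0\in\partial C$, and let $C_-$ be the chamber opposite to $C$ at $\kappa_0$. There are a tempered induction datum $\omega=(P,\delta,t)$ and a possibly reducible projective representation $\varrho$ of its analytic R-group such that*
$$\chi_{C,\kappa_0}=\pi(\omega,\varrho),\qquad\chi_{C_-,\kappa_0}=\pi(\omega,\varrho\otimes{\det}_{E^P}),\qquad\varepsilon_{C_-}=(-1)^{\dim E^P}\varepsilon_C.$$

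The R-group notation is recalled in §4. Theorems B and C use Theorem CO as input, and in classical types they overlap with [CKK]. The proofs below contain no case-by-case analysis.

**Example.** Take $G_2$ with $z=1$, $k\equiv1$, and coroots of squared lengths $2$ and $6$. The elliptic elements of $W_0$ are the rotations by $j\pi/3$ with $1\le j\le5$. The two subregular discrete series have elliptic classes $1+2\cos(j\pi/3)$ and $(-1)^j$, both with $c_0=2$.

For $u=1$ and $L_1=\alpha^\perp$ we have $c_1=|\alpha^\vee|^2/4$ and $c_2=0$. Condition (3) says that $x$ is within $30^\circ$ of $L_1$ if $\alpha$ is long, and within $60^\circ$ if $\alpha$ is short. So one long root and two short roots contribute. The coefficients are $1,1,1$ for the first class and $-1,1,1$ for the second. This gives the known dimensions $3$ and $1$.

**Sources of the ideas.** The proof of (2) is modelled on Harish-Chandra's use of matching conditions for real groups [HC], and on the derivative jumps in Yang's particle system [HO]. The map $\eta$ below is Drinfeld's choice of generators, and $\Omega_L$ plays the role of the spin Casimir element of [BCT]. The operator in Theorem C(1) imitates Arthur's truncation [Ar]. Its limit at a wall is the tempered duality of Bettaïeb, which is related to R-groups in the $p$-adic setting in [BH].

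## 2. The class function $\Theta_\pi$

Let $(\pi,M)$ be an $\mathcal H_\kappa$-module. Write $M=\bigoplus_zM_z$ according to the unitary parts of the weights. On $M_z$ we have $\pi(\theta_x)=z(x)e^{\xi(x)}$, where $\xi:E\to\operatorname{End}M$ is linear, and its values commute and have real eigenvalues.

We use the scaling theorem [Op, Theorem 5.3; So, §§4.1–4.2]. It gives representations $\pi_h$ of $\mathcal H_{h\kappa}$ on $M$, analytic in $h\in[-1,1]$, with
$$\pi_1=\pi,\qquad\pi_h(\theta_x)|_{M_z}=z(x)e^{h\xi(x)}.$$
The construction is functorial. It rescales the Bernstein subalgebra and fixes the normalized intertwining elements, so it commutes with restriction to each $\mathcal H^P$. The scaling limit is $\pi_0$, and we write $w$ for $\pi_0(w)$.

Let $\mathbf k_\alpha$ act on $M_z$ by $k_\alpha$ if $\alpha\in R_z$, and by $0$ otherwise. The next lemma is a form of Lusztig's passage to the graded algebra [L89].

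**Lemma 1.** *There is a $W_0$-equivariant linear map $\eta:E\to\bigoplus_z\operatorname{End}M_z$ such that, for all $g\in W_0$,*
$$g\,\xi(g^{-1}x)\,g^{-1}=\eta(x)+\frac12\sum_{\alpha\in gR^+}(x,\alpha^\vee)\mathbf k_\alpha s_\alpha.\tag{4}$$
*For an orthonormal basis $(e_i)$ of $E$, the operator $\Delta=\sum_i\xi(e_i)^2$ commutes with $W$.*

*Proof.* Let $\alpha\in F$ and $s=s_\alpha$. Let $x\in X$ with $m=(x,\alpha^\vee)\ge0$. The Bernstein relation in $\mathcal H_{h\kappa}$ is
$$\theta_xN_s-N_s\theta_{sx}=\sum_{j=0}^{m-1}2\sinh\big(h\kappa(t_{j\alpha}s)\big)\,\theta_{x-j\alpha}.$$
Apply $\pi_h$, differentiate at $h=0$, and take the block from $M_{sz}$ to $M_z$. The two terms containing the derivative of $\pi_h(N_s)$ cancel in this block. The right side gives $0$ if $sz\ne z$, and $z(x)mk_\alpha$ if $sz=z$. Indeed, in the latter case either $z(\alpha)=1$ and all the $\kappa(t_{j\alpha}s)$ agree, or $\alpha^\vee\in2Y$, $m$ is even, and $\kappa(t_{j\alpha}s)$ depends only on the parity of $j$. By linearity,
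$$\xi(x)s-s\xi(sx)=(x,\alpha^\vee)\mathbf k_\alpha\qquad(x\in E).\tag{5}$$

The map $T(x)=\frac12\sum_{\beta>0}(x,\beta^\vee)\mathbf k_\beta s_\beta$ also satisfies (5), because $s$ permutes $R^+\setminus\{\alpha\}$. So $\eta=\xi-T$ is equivariant, and (4) follows.

By (5), $s$ commutes with $\xi(x)$ for $x\perp\alpha$. Also $\xi(\alpha)s+s\xi(\alpha)=2\mathbf k_\alpha$ commutes with $\xi(\alpha)$, so $s$ commutes with $\xi(\alpha)^2$. Hence $s$ commutes with $\Delta$. Translations commute with $\Delta$ because they are scalar on each $M_z$. ∎

Define
$$\Xi(x)=\eta(x)+\frac12\sum_{\alpha>0}|(x,\alpha^\vee)|\,\mathbf k_\alpha s_\alpha,\qquad\Theta_z(u,x)=\operatorname{tr}\big(ue^{\Xi(x)}\mid M_z\big),$$
the latter for $u\in W_z$ and $x\in E^u$. The map $\Xi$ is continuous and equivariant, and it equals $\xi$ on the dominant chamber.

Define $\Theta_\pi$ by (1). Equivalently, $\Theta_\pi(w)=\operatorname{tr}(we^{\Xi(\nu_w)})$, where $\nu_{t_xu}=\mathrm{pr}_{E^u}x$ is the Newton vector. This is a class function on $W$, and it is additive in $\pi$. The first two properties listed after (1) are immediate. We now prove the third.

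Call $a\tau\in W$ *standard* if, for some $K\subset S$ with $W_K$ finite,

- $a\in W_K$ and $\tau K\tau^{-1}=K$;
- $\tau$ is shortest in $W_K\tau$;
- $\ell(\tau^j)=j\ell(\tau)$ for all $j\ge1$.

He and Nie [HN, §2] prove that every $w\in W$ can be carried to a standard element by conjugations by simple reflections that never increase length. Modulo commutators, $N_w\equiv N_{sws}$ when $\ell(sws)=\ell(w)$, and $N_w\equiv N_{sws}+(v_s-v_s^{-1})N_{sw}$ when $\ell(sws)<\ell(w)$. By induction on length, every $N_w$ is congruent to a $\mathbb Z[v^{\pm1}]$-combination of standard $N_{a\tau}$.

Fix $K$ and $\tau$. Choose $m\ge1$ such that $\tau^m$ is a translation $t_\mu$ centralizing $K$. Let $\gamma$ generate a cyclic group of order $m$ that acts on $K$ as $\tau$ does. Let $\mathcal H_K$ be the finite Hecke algebra of $W_K$.

Over $\mathbb Q(v)$, the algebra $\mathcal H_K\rtimes\langle\gamma\rangle$ is isomorphic to the group algebra of $W_K\rtimes\langle\gamma\rangle$. On simply-laced components, use Lusztig's isomorphism [L81], which commutes with diagram automorphisms. On the other components, use [GP, Theorem 9.3.5] and transport the isomorphism along the $\gamma$-orbit. A power of $\tau$ stabilizing such a component acts trivially on it, because it preserves root lengths.

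So the irreducible characters $\psi$ of $W_K\rtimes\langle\gamma\rangle$ deform to generic characters $\psi_v$. Their values on the $N_a\gamma^j$ are integral over $\mathbb Z[v^{\pm1}]$, and hence lie in $\overline{\mathbb Z}[v^{\pm1}]$. The algebra is semisimple at each $\kappa\in\mathcal Q$, so by Tits' theorem the $\psi_\kappa$ are its distinct irreducible characters.

Let $\mathcal E$ consist of one extension of each $\gamma$-stable irreducible character of $W_K$. By Clifford theory, each generic irreducible character restricts on $\mathcal H_K\gamma$ either to zero or to a root of unity times some $\psi_v$ with $\psi\in\mathcal E$. For each $\kappa$, the restrictions of the $\psi_\kappa$ with $\psi\in\mathcal E$ are linearly independent.

**Proposition 2.** *There are numbers $A_\psi$ such that, for all $a\in W_K$,*
$$\operatorname{tr}\pi(N_{a\tau})=\sum_{\psi\in\mathcal E}A_\psi\,\psi_\kappa(N_a\gamma),\qquad\Theta_\pi(a\tau)=\sum_{\psi\in\mathcal E}A_\psi\,\psi(a\gamma).\tag{6}$$
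*Either identity determines the $A_\psi$. In particular,*
$$A_\psi=|W_K|^{-1}\sum_{a\in W_K}\overline{\psi(a\gamma)}\,\Theta_\pi(a\tau).$$
*For a genuine module, each $A_\psi$ is a finite sum of $m$-th roots of eigenvalues of $\pi(\theta_{\mu^+})$, where $\mu^+$ is the dominant conjugate of $\mu$.*

*Proof.* Write $\mu=g\mu^+$ with $g\in W_0$. We have $gt_{\mu^+}=t_\mu g$, and lengths add on both sides. Thus $N_\tau^m=N_{t_\mu}=N_g\theta_{\mu^+}N_g^{-1}$. Let $U_h$ and $V_h$ be the conjugates by $\pi_h(N_g)$ of $\pi_0(t_{\mu^+})$ and $\xi(\mu^+/m)$. Then
$$\pi_h(N_\tau)^m=U_he^{mhV_h},\qquad V_0=\Xi(\mu/m).$$
For $h>0$, both $U_h$ and $V_h$ are polynomials in $\pi_h(N_\tau)^m$. So they commute with $\pi_h(N_\tau)$ and $\pi_h(\mathcal H_K)$. By continuity they also do so at $h=0$.

The joint eigenvalues of $(U_h,V_h)$ do not depend on $h$, and the joint generalized eigenspaces vary continuously. Take one, with eigenvalues $(\zeta^m,r)$. Letting $\gamma$ act by $\zeta^{-1}\pi_h(N_\tau)e^{-hV_h}$ makes it a module over $\mathcal H_{K,h\kappa}\rtimes\langle\gamma\rangle$. The multiplicity $n_\psi$ of each irreducible $\psi_{h\kappa}$ is continuous in $h\in[0,1]$, and is therefore constant.

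At $h=1$, this eigenspace contributes $\zeta e^r\sum n_\psi\psi_\kappa(N_a\gamma)$ to $\operatorname{tr}\pi(N_{a\tau})$. Since $(a\tau)^m\in W_Kt_\mu$, the Newton vector of $a\tau$ is $\mu/m$. So at $h=0$ the eigenspace contributes $\zeta e^r\sum n_\psi\psi(a\gamma)$ to $\Theta_\pi(a\tau)=\operatorname{tr}(a\tau e^{V_0})$. Summing over the eigenspaces gives (6) and the last assertion. The formula for $A_\psi$ is the orthogonality relation on the coset $W_K\gamma$. ∎

## 3. Jump relations and the proof of the formula

**Lemma 3.** *Let $u$ be an orthogonal transformation of $E$, and let $L=E^u$.*

1. *If $\alpha\not\perp L$, then $E^{us_\alpha}=L\cap\alpha^\perp$.*
2. *If $\alpha,\beta\perp L$ and $(\alpha,(1-u)^{-1}\beta)\ne0$, then $E^{us_\alpha s_\beta}=L$.*

*Proof.* The equation $us_\alpha x=x$ says that $(1-u^{-1})x=(x,\alpha^\vee)\alpha$. The left side lies in $L^\perp$, which gives (1).

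On $L^\perp$, the operator $B=(1-u)^{-1}$ satisfies $B+B^*=1$. So $p=B^*\alpha$ has $(p,\alpha^\vee)=1$, and the same equation gives $E^{us_\alpha}=L\oplus\mathbb Rp$. Since $(p,\beta)\ne0$, part (1) applied to $us_\alpha$ gives (2). ∎

Fix $z$, and suppose for now that all weights of $\pi$ have real parts of the same squared length $c$. We work on $M_z$.

Let $L$ be the fixed space of an element of $W_z$, and let $G_L$ be its pointwise stabilizer in $W_z$. The *walls* of $L$ are the hyperplanes $L\cap\alpha^\perp$ with $\alpha\in R_z\setminus L^\perp$. The *regions* of $L$ are the components of their complement.

For a region $D$, the set
$$R_D=(R_z^+\cap L^\perp)\cup\{\alpha\in R_z:(\alpha,D)>0\}$$
has the form $R_z\cap gR^+$ with $g\in W_0$. By Lemma 1, the operators
$$\xi_D(x)=\eta(x)+\frac12\sum_{\alpha\in R_D}k_\alpha(x,\alpha^\vee)s_\alpha\qquad(x\in E)$$
commute and have real eigenvalues. Moreover $\sum_i\xi_D(e_i)^2=\Delta$ has the single eigenvalue $c$. On $\overline D$ we have $\xi_D=\Xi$, so $\xi_D(L)$ commutes with $G_L$.

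For $\lambda\in L$, let $M(D,\lambda)$ be the generalized $\lambda$-eigenspace of $\xi_D|_L$. Define $m_D(\lambda)\in\mathcal F_L$ by $m_D(\lambda)(u)=\operatorname{tr}(u\mid M(D,\lambda))$. Then
$$\Theta_z(u,x)=\sum_{\lambda\in L}m_D(\lambda)(u)\,e^{(\lambda,x)}\qquad(x\in\overline D).\tag{7}$$

**Lemma 4.** $\Omega_L\,m_D(\lambda)=(c-|\lambda|^2)\,m_D(\lambda)$.

*Proof.* The space $M(D,\lambda)$ is stable under $G_L$ and $\xi_D(E)$. All traces below are taken on it. For $x\in L^\perp$, write $\xi_D(x)=\eta'(x)+T'(x)$, where
$$T'(x)=\frac12\sum_{\alpha\in R_z^+\cap L^\perp}k_\alpha(x,\alpha^\vee)s_\alpha.$$
The map $\eta'$ is $G_L$-equivariant, because $G_L$ permutes the roots that are positive on $D$. Hence $[\eta'(x),s_\alpha]=(x,\alpha^\vee)\eta'(\alpha)s_\alpha$ for $\alpha\in R_z\cap L^\perp$. It follows that $[\eta'(x),T'(y)]$ is symmetric in $x$ and $y$. Since the $\xi_D(x)$ commute,
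$$[\eta'(x),\eta'(y)]=-[T'(x),T'(y)].$$
Also, $s_\alpha$ anticommutes with $\eta'(\alpha)$. So for an orthonormal basis $(e_i)$ of $L^\perp$ the cross terms cancel in
$$\Delta':=\sum_i\xi_D(e_i)^2=\sum_i\eta'(e_i)^2+\sum_iT'(e_i)^2.$$

Let $E^u=L$. Put $p(x,y)=\operatorname{tr}(u\eta'(x)\eta'(y))$ and $q(x,y)=\operatorname{tr}(uT'(x)T'(y))$. Equivariance and cyclicity of the trace give $p(x,y)=p(y,ux)$. Therefore
$$p(y,(1-u)x)=p(y,x)-p(x,y)=q(x,y)-q(y,x).$$
Set $y=e_i$ and $x=Be_i$, with $B=(1-u)^{-1}$, and sum over $i$. Using $B+B^*=1$, we obtain
$$\operatorname{tr}(u\Delta')=\sum_iq\big((B-B^*+1)e_i,e_i\big)=2\sum_iq(Be_i,e_i)=(\Omega_Lm_D(\lambda))(u).$$

Finally, $\Delta-\Delta'$ is the sum of the squares of $\xi_D$ over an orthonormal basis of $L$. So $\Delta'$ commutes with $u$ and has the single eigenvalue $c-|\lambda|^2$ on $M(D,\lambda)$. ∎

**Lemma 5 (jump relation).** *Let $D,D'$ be regions of $L$ that are adjacent along a region $D''$ of a wall $H$. Let $e\in L$ be the unit normal to $H$ pointing towards $D$. If $\lambda=\mu+ne$ with $\mu\in H$ and $n>0$, then*
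$$m_D(\lambda)-m_{D'}(\lambda)=\frac1n\,\Pi_L^{c-|\lambda|^2}J_{L,H}\,m_{D''}(\mu).$$

*Proof.* For $y\in D''$ we have $\xi_D(y)=\xi_{D'}(y)=\Xi(y)$. On the other hand,
$$\xi_D(e)-\xi_{D'}(e)=\sum_{\alpha\in R_z^+,\ L\cap\alpha^\perp=H}k_\alpha|\mathrm{pr}_L\alpha^\vee|\,s_\alpha.$$
Put $j(t)=m_D(\mu+te)-m_{D'}(\mu+te)$. Expand $\operatorname{tr}(u\exp\Xi(y))$ and $\operatorname{tr}(u\,\xi_D(e)\exp\Xi(y))$ in generalized eigenspaces, and subtract the corresponding expansions for $D'$. Comparing coefficients of $\exp(\mu,y)$ gives
$$\sum_tj(t)=0,\qquad\sum_tt\,j(t)=2J_{L,H}\,m_{D''}(\mu).$$
Apply $\Pi_L^{c-|\lambda|^2}$ to both identities. By Lemma 4, only $t=\pm n$ survive. The first identity gives $j(-n)=-j(n)$, and the second then gives the result. ∎

Consider the following condition on a virtual module $\pi$.

> **(S)** For every $Q\ne F$, no irreducible module with exponent in $\overline{D_Q}$ has nonzero coefficient in $r_Q\pi$.

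Supertempered virtual modules satisfy (S). Indeed, an exponent of a tempered module is nonpositive on $\overline{D_Q}$, so it lies in $\overline{D_Q}$ only if it is zero.

**Proposition 6.** *If $\pi$ satisfies (S) and has elliptic class $f$, then (2) holds for $\pi$. In particular, $\pi$ is determined by $f$.*

*Proof.* Decompose $\pi=\sum_c\pi^c$ according to the squared length $c$ of the real part of the central character. Each $\pi^c$ satisfies (S). By Lemma 4 with $L=0$, the elliptic class of $\pi^c$ has Fourier coefficients $\Pi_0^cf_z$. So it suffices to treat $\pi=\pi^c$. We extend $m_D$ to virtual modules by linearity.

We first claim that
$$m_D(\lambda)=0\quad\text{if }L\ne0\text{ and }\lambda\in\overline D.\tag{8}$$
As the fixed space of an element of $W_0$, the space $L$ is an intersection of root hyperplanes of $R$. So some facet $gD_Q\subset D$ is open in $L$ and has $\lambda$ in its closure, and $Q\ne F$. On that facet, and hence on $L$, we have $\xi_D(x)=g\xi(g^{-1}x)g^{-1}$.

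Consider the summand of $r_Q\pi$ with exponent $g^{-1}\lambda\in\overline{D_Q}$. The number $m_D(\lambda)(u)$ is the trace of $g^{-1}ug\in W_Q$ on the $g^{-1}z$-eigenspace of its scaling limit. By (S), this summand is zero as a virtual module. This proves (8).

Now fix $\lambda\in L$, where $d=\dim L>0$. For generic $x\in L$, write $m_x$ for $m_D$ with $x\in D$. The ray $x+t\lambda$, $t\ge0$, crosses walls one at a time and ends in a region whose closure contains $\lambda$.

The ray crosses a wall $H$ exactly when the components of $x$ and $\lambda$ normal to $H$ point in opposite directions. If their lengths are $x_d$ and $n_d$, the crossing time is $t_d=x_d/n_d$. Adding the jumps from Lemma 5 and using (8), we get
$$m_x(\lambda)=-\sum_{H\text{ crossed}}\frac1{n_d}\,\Pi_L^{c-|\lambda|^2}J_{L,H}\,m_{x+t_d\lambda}(\mathrm{pr}_H\lambda).\tag{9}$$

The map $x\mapsto x+t_d\lambda$ is the linear projection onto $H$ along $\lambda$. So for generic $x$ its value is generic in $H$, and we may iterate (9). The next ray is $\mathrm{pr}_H(x+t\lambda)$, $t\ge t_d$.

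After $d$ steps we obtain a sum over complete flags $L_\bullet$. A flag occurs exactly when the components of $x$ and $\lambda$ in each line $L_i\cap L_{i-1}^\perp$ are opposite, and their lengths $x_i,n_i$ satisfy (3). For such a flag,
$$(\lambda,x)=-\sum_in_ix_i,$$
and the projection used on $L_i$ is $\Pi_{L_i}^{c_i}$ with $c_i=c-n_1^2-\dots-n_i^2$. Conversely, $x$, $L_\bullet$ and $c_\bullet$ determine $\lambda$.

Only finitely many $\lambda$ contribute to (7) or (2), so only finitely many hyperplanes need to be excluded. Substituting in (7) proves (2) for generic $x$. The set of terms is constant on each remaining open cone, so the identity extends to the closure of that cone by continuity.

Finally, $\Theta_\pi$ determines the character of $\pi$ by Proposition 2. ∎

## 4. R-groups and the existence of $I(f;\kappa)$

We recall results from [Op, DO08, DO11, OS13]; see the introduction and §1 of [OS13] for a summary.

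A tempered induction datum $\omega=(P,\delta,t)$ consists of $P\subset F$, a discrete series $\delta$ of the semisimple quotient of $\mathcal H^P$, and a unitary twist $t$. For $Q\supset P$, the induced $\mathcal H^Q$-module $\pi^Q(\omega)$ is tempered and semisimple. It is naturally a subspace of $\pi(\omega)=\pi^F(\omega)$.

A finite groupoid $\mathcal W$ acts on these data. An arrow $g$ with source $P$ consists of an element $w\in W_0$ with $wP\subset F$, together with a finite twist. It acts on $E$ through $w$. There are invertible normalized intertwiners $I_g:\pi(\omega)\to\pi(g\omega)$, multiplicative up to scalars.

- **(R1)** The $I_g$ with $g\omega=\omega'$ span $\operatorname{Hom}(\pi(\omega),\pi(\omega'))$. The same holds for each $\mathcal H^Q$, and the operators for $\mathcal H^Q$ induce the corresponding operators for $\mathcal H_\kappa$.
- **(R2)** Tempered modules decompose into blocks indexed by the orbits $\mathcal W\omega$. The simple objects of a block are the constituents of $\pi(\omega)$.
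- **(R3)** The stabilizer of $\omega$ is $\mathcal W_\omega=W(R_\omega)\rtimes\mathfrak R_\omega$. Here $R_\omega$ is a root system in $E^P$, and the R-group $\mathfrak R_\omega$ preserves its positive roots. The $I_g$ with $g\in\mathfrak R_\omega$ form a basis of $\operatorname{End}\pi(\omega)$. Thus $\pi(\omega)=\bigoplus_\varrho\varrho\otimes\pi(\omega,\varrho)$, over the irreducible modules $\varrho$ of this twisted group algebra.
- **(R4)** We have
$$EP\big(\pi(\omega,\varrho),\pi(\omega,\varrho')\big)=\frac1{|\mathfrak R_\omega|}\sum_{g\in\mathfrak R_\omega}\det(1-g\mid E^P)\operatorname{tr}\varrho(g)\,\overline{\operatorname{tr}\varrho'(g)}.$$

We extend $\pi(\omega,\varrho)$ additively in $\varrho$. For $g\in\mathfrak R_\omega$, put
$$\Phi_g=\sum_\varrho\operatorname{tr}\varrho(g)\,\pi(\omega,\varrho).$$
Its character is the trace on $\pi(\omega)$ twisted by $I_g$. As $\omega$ and $g$ vary, the $\Phi_g$ span the tempered virtual modules.

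Call $g$ *regular* if $(E^P)^g=0$. The group $\mathfrak R_\omega$ fixes the sum of the positive roots of $R_\omega$. So if it has a regular element, then $R_\omega=\emptyset$ and $\mathcal W_\omega=\mathfrak R_\omega$.

**Lemma 7.** *Suppose that $\mathcal W_\omega=\mathfrak R_\omega$. Let $a_Q(g)$ be the number of $W_0$-translates of $D_Q$ contained in $(E^P)^g$. Then $i_Qr_Q^0\Phi_g=a_Q(g)\Phi_g$. If $a_Q(g)=0$, then $r_Q^0\Phi_g=0$.*

*Proof.* Let $D\subset E^P$ be a translate of $D_Q$. Choose a Weyl chamber on which $P$ is positive and whose closure contains both $D$ and an open subset of $E^P$. Moving it to the dominant chamber gives an arrow $l$ with $lD=D_Q$ and $lP\subset Q$. Put
$$S_D=I_l^{-1}\big(\pi^Q(l\omega)\big)\subset r_Q^0\pi(\omega).$$
Any two arrows from $P$ carrying $D$ to $D_Q$ differ by an arrow for $\mathcal H^Q$. So by (R1), $S_D$ is independent of $l$. It follows that $I_gS_D=S_{gD}$. By construction, the natural map $i_QS_D\to\pi(\omega)$ is an isomorphism.

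We claim that $r_Q^0\pi(\omega)=\bigoplus_DS_D$. Suppose that the map $\bigoplus_DS_D\to\pi(\omega)$ has a nonzero kernel. By semisimplicity, the kernel receives a nonzero map from some $\pi^Q(\omega')$ with $\omega'\in\mathcal W\omega$.

By (R1) and Frobenius reciprocity, the $D$-component of this map corresponds to a linear combination of operators $I_l$ with $l\omega'=\omega$ and $lD_Q=D$. Since $\mathcal W_\omega=\mathfrak R_\omega$, all the operators $I_l$ with $l\omega'=\omega$ are linearly independent. The components sum to zero, so each is zero. This contradiction shows that the sum is direct.

Next we compare dimensions. The weights of $\pi(\omega)$ are the translates of the inducing weights by the $w\in W_0$ with $wP\subset R^+$. Their real parts are $\sum_{\alpha\in P}\lambda_\alpha w\alpha^\vee$, with all $\lambda_\alpha<0$. Such a vector is orthogonal to $E^Q$ exactly when $w^{-1}D_Q\subset E^P$. Each $D$ arises from $|W_Q|/|W_P|$ of these $w$, and $\dim S_D=\dim\delta\cdot|W_Q|/|W_P|$. This proves the claim.

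In a trace twisted by $I_g$, only the summands with $gD=D$ contribute. These are the facets contained in $(E^P)^g$. For each of them, the isomorphism $i_QS_D\to\pi(\omega)$ commutes with $I_g$. Both assertions follow. ∎

*Proof of Theorem A.* By Proposition 6, only existence remains.

Solleveld [So, Introduction and §4.4] proved that the scaling limit is an isomorphism from the rational Grothendieck group of tempered $\mathcal H_\kappa$-modules to that of tempered $W$-modules. The characters of the latter span the elliptic class functions, by the Fourier expansion in §1. So $f$ is the elliptic class of a linear combination of virtual modules $\Phi_g$.

If $g$ is not regular, then (R4) and column orthogonality for projective characters give $EP(\Phi_g,\Phi_g)=0$. So $\Phi_g$ has elliptic class zero and may be discarded. If $g$ is regular, then $a_Q(g)=0$ for all $Q\ne F$, and $\Phi_g$ is supertempered by Lemma 7. ∎

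## 5. Proof of Theorem B

Choose $\kappa_1\in C$ such that the numbers $e^{\kappa_1(s)}$ are algebraically independent over $\mathbb Q$, and identify them with the variables $v_s$. Put $\pi=\pi_{b,\kappa_1}$ and $n=\dim\pi$.

**Integrality.** By Theorem CO, the eigenvalues of $\pi(\theta_x)$ are roots of unity times monomials in $v$. Proposition 2 then shows that every $\operatorname{tr}\pi(N_w)$ is integral over $\mathbb Z[v^{\pm1}]$.

An elliptic element has finite order, so it is conjugate to a standard element $a\tau$ with $\mu=0$. For such $\tau$, the $A_\psi$ are sums of roots of unity. There are finitely many elliptic classes, so the field $\mathbb Q(b)$ generated by the values of $b$ is a number field.

**The field of definition.** Let $\sigma$ be an automorphism of $\mathbb C$ fixing $\mathbb Q(b)(v)$. Applying $\sigma$ to matrix entries gives an irreducible $\mathcal H_{\kappa_1}$-module $\pi^\sigma$. Its weights have the same real parts as those of $\pi$, so it is a discrete series.

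Applying $\sigma$ to the first identity in (6) gives
$$\operatorname{tr}\pi^\sigma(N_{a\tau})=\sum_{\psi\in\mathcal E}\sigma(A_\psi)\,(\sigma\psi)_{\kappa_1}(N_a\gamma).$$
The set $\sigma\mathcal E$ is another choice of extensions. So Proposition 2 gives $\Theta_{\pi^\sigma}(a\tau)=\sigma\Theta_\pi(a\tau)$. Hence $\pi^\sigma$ has elliptic class $\varepsilon_Cb$, and $\pi^\sigma\cong\pi$ by Theorem CO.

It follows that $\operatorname{tr}\pi(N_w)\in\mathbb Q(b)(v)$. Being integral over $\mathbb Z[v^{\pm1}]$, it lies in $\mathcal O_b[v^{\pm1}]$. Define $\chi_C(N_w)$ to be this Laurent polynomial. This gives (1).

**Specializations.** The functional $\chi_C$ is a trace with $\chi_C(1)=n$. It satisfies the Frobenius identity for $n\times n$ matrices, which expresses the vanishing of the $(n+1)$-st exterior power. Indeed, on basis elements these are identities in $\overline{\mathbb Q}[v^{\pm1}]$ that hold at $\kappa_1$.

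Over an algebraically closed field of characteristic zero, a trace with these properties is the character of a semisimple $n$-dimensional representation. This is the theorem of Procesi and Taylor on pseudocharacters; see [Ro]. It gives (2).

**Weights and elliptic class.** There are $r_1,\dots,r_n\in W_0r_b$ such that $\chi_C(\theta_x)=\sum_ir_i(x)$ at $\kappa_1$, and hence identically in $v$. So the weights of $\chi_{C,\kappa}$ are the $r_i(\kappa)$. Their real parts $\lambda_i(\kappa)$ are linear in $\kappa$.

When $\mu=0$, the $A_\psi$ are algebraic numbers, so the first identity in (6) holds identically in $v$. By Proposition 2, $\chi_{C,\kappa}$ has elliptic class $\varepsilon_Cb$ for every $\kappa\in\mathcal Q$.

**The chamber.** Put
$$C^*=\{\kappa:\lambda_i(\kappa)_\alpha<0\text{ for all }i\text{ and all }\alpha\in F\}.$$
This is an open convex cone containing $\kappa_1$. For $\kappa\in C^*$, the module $\chi_{C,\kappa}$ is a sum of discrete series and has elliptic class $\varepsilon_Cb$. Since $\mathcal B$ is orthonormal, Theorem CO forces $\kappa\in\mathcal Q_b$ and $\chi_{C,\kappa}=\pi_{b,\kappa}$. As $C^*$ is connected, $C^*\subset C$.

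If $C^*\ne C$, there is a point $\kappa\in C\cap\partial C^*$. By continuity, $\chi_{C,\kappa}=\pi_{b,\kappa}$. This is a discrete series, so $\kappa\in C^*$, a contradiction. Thus $C^*=C$, and the corresponding weak inequalities define $\overline C$. This proves (3) and the defining property of $\chi_C$. Uniqueness holds because $C$ is Zariski dense.

**Limits.** The limit in [CO, §3.2] is the specialization at $\kappa_0$ of an algebraic family that equals $\pi_{b,\kappa}$ along an arc in $C$ ending at $\kappa_0$. By continuity, its character is $\chi_{C,\kappa_0}$. This proves (4). ∎

## 6. Proof of Theorem C

For a module $\pi$, put $\mathsf T\pi=\sum_{P\subset F}(-1)^{|F\setminus P|}i_Pr_P^+\pi$.

**Lemma 8.** *Let $\pi$ have elliptic class $f$, and suppose that all coordinates $\lambda_\alpha$ of the real parts of its weights are nonzero. Then $\mathsf T\pi=I(f;\kappa)$.*

*Proof.* The elliptic class of $\mathsf T\pi$ is $f$. By Proposition 6, it suffices to check (S).

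We use the Mackey formula [CH, §4.1]:
$$r_Qi_P=\sum_w i^Q_{wP'}\circ w\circ r^P_{P'},\qquad P'=P\cap w^{-1}Q.$$
The sum is over the $w\in W_0$ with $w^{-1}Q\subset R^+$ and $wP\subset R^+$. Superscripts indicate induction and restriction inside a parabolic subalgebra.

Fix $Q\ne F$ and $w$ with $w^{-1}Q\subset R^+$. Put
$$F_w=F\cap w^{-1}Q,\qquad F_w^-=\{\alpha\in F:w\alpha<0\}.$$
Fix also $P'\subset F_w$ and a composition factor of $r_{P'}\pi$. Let $\lambda$ be the real part of one of its weights, and put $A=\{\alpha\in F:\lambda_\alpha>0\}$.

These data contribute to $r_Q\mathsf T\pi$ only if $F_w\setminus P'\subset A$. In that case the contributing sets $P$ are exactly those with
$$F\setminus P=(F_w\setminus P')\cup Z,\qquad F_w^-\subset Z\subset A\setminus F_w.$$
Their signed count is zero unless $F_w^-=A\setminus F_w$.

Suppose that this equality holds, and let $x\in\overline{D_Q}$. Every term of
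$$(w\lambda,x)=\sum_{\alpha\in F}\lambda_\alpha\,(w\alpha^\vee,x)$$
is nonpositive; the terms with $\alpha\in F_w$ are zero. If $x\ne0$, some term is negative, because all $\lambda_\alpha\ne0$.

So each surviving exponent $\mathrm{pr}_{E^Q}w\lambda$ is strictly negative on the nonempty set $\overline{D_Q}\setminus\{0\}$. It therefore does not lie in $\overline{D_Q}$. ∎

**Part (1).** The coordinates $\lambda_i(\kappa)_\alpha$ from §5 are nonzero linear forms in $\kappa$. Away from their zeros, Lemma 8 gives $\mathsf T\chi_{C,\kappa}=\varepsilon_CI(b;\kappa)$. For $\kappa\in C'$ we have $I(b;\kappa)=\varepsilon_{C'}\pi_{b,\kappa}$, which proves (1).

**Part (2).** Choose $\kappa'\in C$ and put $\kappa_y=\kappa_0+y(\kappa'-\kappa_0)$. For small $y>0$ we have $\kappa_y\in C$ and $\kappa_{-y}\in C_-$.

*Step 1: the limit lies in one block.* Taylor expansion along $\kappa_y$ gives a homomorphism $\Lambda\to\mathbb C[[y]]$. By the theorem on pseudocharacters, $\chi_C$ is the character of a representation over a finite extension of $\mathbb C((y))$. Let $\mathbb O$ be the valuation ring of this extension, with uniformizer $\varpi$.

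Since $\chi_{C,\kappa'}$ is irreducible, there are $w_1,\dots,w_{n^2}\in W$ such that $\det\big(\chi_C(N_{w_i}N_{w_j})\big)$ is nonzero at $y=1$. It is then a nonzero power series. So the $N_{w_i}$ span the matrix algebra, and the representation is irreducible.

The image of $\mathcal H_\Lambda\otimes_\Lambda\mathbb O$ lies in the trace-dual of the $\mathbb O$-span of these elements. It is therefore finitely generated over $\mathbb O$, and stabilizes a lattice $\mathcal M$. The reduction $\mathcal M/\varpi\mathcal M$ has the tempered character $\chi_{C,\kappa_0}$.

The central element $\varpi$ kills any extension between two non-isomorphic constituents of this reduction. Such an extension is thus a tempered $\mathcal H_{\kappa_0}$-module. By (R2), it splits if the constituents lie in different blocks.

Hence each $\mathcal M/\varpi^j\mathcal M$ decomposes canonically according to blocks, and so does their inverse limit $\mathcal M$. By irreducibility, only one block occurs. Thus $\chi_{C,\kappa_0}=\pi(\omega,\varrho)$ for some $\omega=(P,\delta,t)$ and $\varrho$.

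The elliptic class of this module has norm $1$. By (R4), $\mathfrak R_\omega$ contains a regular element. So Lemma 7 applies to $\omega$.

*Step 2: passage to the limit.* Let $y>0$ be small. A coordinate $\lambda_i(\kappa_{-y})_\alpha$ is positive if it vanishes at $\kappa_0$, and is negative otherwise. So Lemma 8 applies at $\kappa_{-y}$. Moreover, $r_Q^+\chi_{C,\kappa_{-y}}$ consists of exactly those weights $r_i$ whose exponent in $E^Q$ vanishes at $\kappa_0$.

Choose $x\in X\cap D_Q$. Factor the characteristic polynomial of $\theta_x$ into the part coming from these weights and the part coming from the others. At $y=0$, the roots of the two factors have modulus $1$ and modulus less than $1$, respectively. So the factors are coprime near $y=0$. The projection onto the first summand is therefore a polynomial in $\theta_x$ whose coefficients are continuous near $y=0$.

It follows that $r_Q^+\chi_{C,\kappa_{-y}}$ tends to $r_Q^0\chi_{C,\kappa_0}$ as $y\downarrow0$. Induction of characters is continuous, because $\mathcal H_\Lambda$ is free of finite rank over $\mathcal H_\Lambda^Q$. In the limit, the identity of part (1) becomes
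$$\chi_{C_-,\kappa_0}=\varepsilon_C\varepsilon_{C_-}\sum_{Q\subset F}(-1)^{|F\setminus Q|}\,i_Qr_Q^0\,\pi(\omega,\varrho).\tag{10}$$

*Step 3: the determinant character.* The subspace $(E^P)^g$ is a union of facets. By Lemma 7 and Euler's relation, the alternating operator in (10) multiplies $\Phi_g$ by
$$\sum_{\text{facets }D\subset(E^P)^g}(-1)^{\dim D}=(-1)^{\dim(E^P)^g}=(-1)^{\dim E^P}\det(g\mid E^P).$$
This holds for every $g\in\mathfrak R_\omega$. By linear independence of projective characters, (10) becomes
$$\chi_{C_-,\kappa_0}=\varepsilon_C\varepsilon_{C_-}(-1)^{\dim E^P}\,\pi(\omega,\varrho\otimes{\det}_{E^P}).$$
Both characters are genuine and nonzero, so the sign is $+1$. This proves (2). ∎
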